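\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{mainlemma}[subsection]{Main Lemma}

\newcommand{\CB}{{\mathcal B}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Mixing of all orders for groups acting on buildings]
{Groups acting on buildings: \\ Mixing implies mixing of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Mozes, a mixing action of a semisimple Lie group with finite
center is mixing of all orders. We prove the same statement for semisimple
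groups over non-archimedean local fields of any characteristic, for closed
groups of tree automorphisms that are doubly transitive on the ends, and for
complete split Kac--Moody groups of arbitrary type over finite fields. For
all these groups we also show that exponential mixing implies exponential
mixing of all orders.
\end{abstract}

\maketitle

\section{The result}

\subsection{Notation}

Let $G$ be a second countable, totally disconnected, locally compact group.
An action of $G$ on a probability space $(X,\mu)$ is assumed to preserve
$\mu$ and to induce a strongly continuous representation $f\mapsto gf$ on
$L^2(X)$. All functions on $X$ will be real and bounded. For
$\mathbf f=(f_1,\dots,f_k)$ and $\mathbf g=(g_1,\dots,g_k)\in G^k$ set
$$E_k(\mathbf f;\mathbf g)=\int_X\prod_{i=1}^k g_if_i-\prod_{i=1}^k\int_X f_i.$$
The action is {\it $k$-mixing} if, for every $\mathbf f$, this number tends
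to $0$ when all the elements $g_i^{-1}g_j$, $i\neq j$, tend to infinity.
{\it Mixing} means $2$-mixing.

Buildings will be locally finite. We regard them as proper CAT(0) spaces,
using the Euclidean or the Davis realization, cf. \cite{AB}, Chapters 11
and 12. The closed ball with center $x$ and radius $r$ is denoted by $B(x,r)$.

\subsection{}

The question whether mixing implies mixing of all orders goes back to
Rokhlin \cite{Ro}, and the answer depends on the group. It is negative for
$\mathbb Z^2$, by an example of Ledrappier \cite{Le}. Mozes \cite{Mo} showed
that it is positive for Lie groups whose adjoint representation is proper,
in particular for connected semisimple Lie groups with finite center.
Gorodnik, Takloo-Bighash and Tschinkel \cite{GTT} obtained a version for
adelic quotients over number fields. Bj\"orklund, Einsiedler and Gorodnik
\cite{BEG} proved quantitative versions for Lie groups and for $S$-algebraic
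and adelic groups in characteristic $0$; see also \cite{Ko}.

These works rely on unipotent one-parameter subgroups and on their polynomial
divergence. We are interested in the same question for the groups that act
on buildings. Most of them are not linear, so this tool is not available.

We will consider pairs $(\CB,\Gamma)$ of the following two kinds.

\smallskip

\noindent (E) $\CB$ is a thick irreducible Euclidean building of dimension
$\geq 1$, and $\Gamma$ is a strongly transitive group of type-preserving
automorphisms of $\CB$.

\smallskip

\noindent (KM) $\CB$ is the positive building of the minimal simply connected
split Kac--Moody group over a finite field, attached to an arbitrary
generalized Cartan matrix, and $\Gamma$ is the image of this group in
$\operatorname{Aut}(\CB)$.

\begin{thm} \label{main}
Let $(\CB_i,\Gamma_i)$, $1\leq i\leq n$, be pairs of type {\em (E)} or
{\em (KM)}. Suppose that $G$ acts continuously and properly by cellular
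isometries on $\CB=\prod \CB_i$, and that its image contains $\prod\Gamma_i$.
Then every mixing action of $G$ is mixing of all orders.
\end{thm}

The theorem applies to the following groups and to their finite products:

\smallskip

\noindent (a) $\bG(F)$, where $\bG$ is an isotropic connected semisimple group
over a non-archimedean local field $F$ of any characteristic;

\smallskip

\noindent (b) closed groups of automorphisms of a thick locally finite tree
that are doubly transitive on its ends (cf. \cite{BM1}, Lemma 3.1.1);

\smallskip

\noindent (c) complete split Kac--Moody groups over finite fields.

\smallskip

In characteristic $0$, case (a) lies within the scope of the methods of
\cite{Mo} and \cite{BEG}. To our knowledge the question was open for (a) in
positive characteristic, and for the classes (b) and (c).

Recall that $G$ has the Howe--Moore property if the matrix coefficients of
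every unitary representation without non-zero invariant vectors vanish at
infinity. This holds in case (a) when $\bG$ is simply connected and almost
$F$-simple \cite{HM}, and in case (b) when $G$ is topologically simple
\cite{BM2}. For buildings of other types see \cite{CT}. Since an ergodic
action of such a group is mixing, we obtain:

\begin{cor}
If a group $G$ as in Theorem \ref{main} has the Howe--Moore property, then
all its ergodic actions are mixing of all orders. This applies, in
particular, to the action on $G/\Lambda$ for any lattice $\Lambda\subset G$.
\end{cor}

\subsection{} \label{setting}

The proof also gives a rate. Assume that $G$ acts continuously, properly and
cocompactly by isometries on a proper CAT(0) space $\CB$, and that $o\in\CB$
is a point whose stabilizer $K$ is open. In the situation of
Theorem \ref{main}, the coordinates of $o$ will be a special vertex for a
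factor of type (E), and the center of the fundamental chamber for a factor
of type (KM). Put
$$|g|=d(o,go),\qquad \Delta(\mathbf g)=\min_{i\neq j}\, d(g_io,g_jo).$$

We call an action of $G$ {\it exponentially $k$-mixing} if there exist
$A,\delta>0$ such that
\begin{equation} \label{exp}
|E_k(\mathbf f;\mathbf g)|\leq
A\,[K:U]^A\, e^{-\delta\Delta(\mathbf g)}\prod_i\|f_i\|_\infty
\end{equation}
for all $\mathbf g\in G^k$, all open subgroups $U\subset K$ and all
$U$-invariant functions $f_i$.

\begin{thm} \label{rate}
Let $G$ be as in Theorem \ref{main}. An exponentially $2$-mixing action of
$G$ is exponentially $k$-mixing for every $k$. The constants of order $k$
depend on the action only through the constants of order $2$.
\end{thm}

For example, let $\bG$ be simply connected and almost $F$-simple of $F$-rank
$\geq 2$, with $\operatorname{char}F\neq 2$. By the uniform bounds on matrix
coefficients due to Oh \cite{Oh}, all ergodic actions of $\bG(F)$ satisfy
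\eqref{exp} for $k=2$ with the same constants. Hence this is true for each $k$.

\subsection{} \label{slow def}

We now introduce the property that will replace polynomial divergence. Let
$\Gamma$ be a group acting by isometries on a proper CAT(0) space $\CB$, and
let $\Gamma_o$ be the stabilizer of a point $o$.

We say that $\Gamma$ is {\it slow} (at $o$) if there is a constant $C>0$ with
the following property. For every $R>0$ there exists a finite chain
$$N_0\subset N_1\subset\dots\subset N_m$$
of subgroups of $\Gamma_o$, each normal in the next, whose fixed-point sets
$Y_i=\CB^{N_i}$ satisfy:

\smallskip

\noindent (i) $Y_0\supset B(o,R)$;

\noindent (ii) $Y_m\subset B(o,C)$;

\noindent (iii) for $i<m$, every point of $Y_i$ is at distance $\leq C$
from $Y_{i+1}$.

\smallskip

Theorems \ref{main} and \ref{rate} will be obtained from the next three
statements.

\begin{thm} \label{slow thm}
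Let $G$, $\CB$ and $o$ be as in Sect. \ref{setting}, and assume that $G$ is
slow.

\smallskip

\noindent{\em (1)} Every mixing action of $G$ is mixing of all orders.

\smallskip

\noindent{\em (2)} Every exponentially $2$-mixing action of $G$ is
exponentially $k$-mixing for all $k$, with constants that depend on the
action only through those of order $2$.
\end{thm}

\begin{prop} \label{euclid}
For a pair of type {\em (E)}, the group $\Gamma$ is slow.
\end{prop}

\begin{prop} \label{km}
For a pair of type {\em (KM)}, the group $\Gamma$ is slow.
\end{prop}

Indeed, a product of two slow groups is slow on the product of the spaces,
as one sees from the chain
$$N_0\times N'_0\subset\dots\subset N_m\times N'_0\subset
N_m\times N'_1\subset\dots\subset N_m\times N'_{m'}.$$
Thus, in the situation of Theorem \ref{main}, the group $\prod\Gamma_i$ is
slow. Taking the preimages of its chains, we find that $G$ is slow as well.
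The action of $G$ on $\CB$ is cocompact, since each $\Gamma_i$ is transitive
on chambers. Therefore Theorem \ref{slow thm} applies.

\subsection{}

The obvious translation of the hypothesis of \cite{Mo} would be to require
that $[K:K\cap gKg^{-1}]\to\infty$ as $g\to\infty$, for a compact open
subgroup $K$. The following example, in the spirit of \cite{Le}, shows that
this condition is not sufficient.

For $n\geq 2$ fix a non-zero vector $e_n\in\BF_2^n$, and let
$K_n\subset GL_n(\BF_2)$ be its stabilizer. Let $G$ be the restricted product
of the groups $GL_n(\BF_2)$ with respect to the $K_n$, and let $K=\prod K_n$.
The index in question is the product of the numbers $2^n-2$ over those $n$
for which $g_n\notin K_n$, so it tends to infinity.

Let $V$ be the restricted tensor product of the spaces $\BF_2^n$ with respect
to the $e_n$, and let $X$ be its Pontryagin dual with the Haar measure. A
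non-zero element of $V$ has the form $v\otimes\bigotimes_{n>n_0}e_n$, and an
element $g$ fixing it must satisfy $g_n\in K_n$ for $n>n_0$. Thus non-trivial
characters of $X$ have compact open stabilizers, and the action on $X$ is
mixing. Now choose $a_n,b_n\in GL_n(\BF_2)$ with $e_n+a_ne_n+b_ne_n=0$. The
elements $a_n$, $b_n$, $a_n^{-1}b_n$ tend to infinity in $G$, while the
character $\chi$ corresponding to $\bigotimes e_n$ satisfies
$\chi\cdot a_n\chi\cdot b_n\chi=1$. Hence the action is not $3$-mixing.

\medskip

We do not know whether every strongly transitive group on a thick locally
finite building of arbitrary type is slow.

\section{The key lemma}

\subsection{}

In this section and the next we prove Theorem \ref{slow thm}. We fix the
constant $C$ of Sect. \ref{slow def}.

Let $v(r)$ be the number of points of the orbit $Go$ in $B(o,r)$. It is
finite, because the action is proper and $K$ is open. Choose $r_0$ with
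$G\cdot B(o,r_0)=\CB$. A point of $Go\cap B(o,r)$ can be joined to $o$ inside
$Go$ by at most $r+1$ steps of length $\leq 2r_0+1$. Hence, for some $c>0$,
\begin{equation} \label{growth}
v(r)\leq e^{c(r+1)}.
\end{equation}

\medskip

Here is the idea. We argue by induction on $k$, as in \cite{Mo}, and we use
averaging and the Cauchy--Schwarz inequality, as in \cite{BEG}. Think of the
function $g_jf_j$ as being located at the point $x_j=g_jo$. We average the
product of the last $k-1$ functions over a subgroup that fixes the first one.
The square of the norm of this average involves $2(k-1)$ functions. If the
subgroup moves each $x_j$ by a bounded amount, these functions fall into
$k-1$ clusters, and the induction hypothesis applies. At the same time, the
subgroup has to move the configuration enough for the average to be small.
The following lemma shows that the two requirements are compatible.

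\begin{mainlemma} \label{key}
Let $M>0$, and let $x_2,\dots,x_k\in Go$ be such that
$\max_j d(o,x_j)\geq M+C$. Then there exists a subgroup $N\subset K$ such that:

\smallskip

\noindent{\em (1)} $d(x_j,hx_j)\leq 2(M+C)$ for all $h\in N$ and all $j$.

\smallskip

\noindent{\em (2)} The $N$-orbit of $\mathbf x=(x_2,\dots,x_k)$ has at least
$2^{M/C}$ elements.
\end{mainlemma}

\subsection{}

We assume the lemma for the moment and derive Theorem \ref{slow thm}. Let
$k\geq 3$, and suppose that the assertion is known for all smaller orders.

For a bounded function $f$, its averages over small open subgroups
$U\subset K$ are bounded by $\|f\|_\infty$ and converge to $f$ in $L^2$.
Therefore in part (1), just as in part (2), we may assume that all the $f_i$
are invariant under an open subgroup $U\subset K$.

Write $f_i=f_i^0+\int f_i$. Then
$$E_k(\mathbf f;\mathbf g)=\sum_{\emptyset\neq I\subset\{1,\dots,k\}}\,
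\Big(\prod_{i\notin I}\int f_i\Big)\int\prod_{i\in I}g_if_i^0.$$
The terms with $|I|=1$ vanish, and those with $1<|I|<k$ are covered by the
induction hypothesis. So we may assume that $\int f_i=0$ and $|f_i|\leq 1$
for all $i$. By the invariance of $\mu$ we may also assume that $g_1=1$.

Let $M,M'>0$, and put $L=2(M+C)$. Define
\begin{align*}
\varepsilon_1&=\sup_{|u_2|,\dots,|u_k|\leq L}
\big|E_{k-1}(f_2\cdot u_2f_2,\dots,f_k\cdot u_kf_k;\,g_2,\dots,g_k)\big|,\\
\varepsilon_2&=\max_{j\geq 2}\ \sup_{|u|>M'}\Big|\int f_j\cdot uf_j\Big|.
\end{align*}
We claim that if $\Delta(\mathbf g)\geq M+C$, then
\begin{equation} \label{basic}
|E_k(\mathbf f;\mathbf g)|^2\leq
\varepsilon_1+\varepsilon_2+[K:U]\,v(M')^{k-1}\,2^{-M/C}.
\end{equation}

Apply Main Lemma \ref{key} to the points $x_j=g_jo$, and set $H=N\cap U$.
Choose $h_1,\dots,h_T\in H$ so that $h_1\mathbf x,\dots,h_T\mathbf x$ are the
distinct elements of $H\mathbf x$. Since $[N:H]\leq [K:U]$, we have
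$$T\geq 2^{M/C}/[K:U].$$

Put $\Psi=\prod_{j\geq 2}g_jf_j$. The function $f_1$ is $H$-invariant, so
$E_k(\mathbf f;\mathbf g)=\int f_1\cdot h_a\Psi$ for every $a$. Averaging
over $a$ and applying the Cauchy--Schwarz inequality, we get
\begin{equation} \label{cs}
|E_k(\mathbf f;\mathbf g)|^2\leq
\frac{1}{T^2}\sum_{a,b}\int \Psi\cdot h_a^{-1}h_b\Psi.
\end{equation}

For a given pair $(a,b)$ set $u_j=g_j^{-1}h_a^{-1}h_bg_j$. Then
$|u_j|=d(h_ax_j,h_bx_j)\leq L$, and
$$\int \Psi\cdot h_a^{-1}h_b\Psi=\int\prod_{j\geq 2}g_j(f_j\cdot u_jf_j)
\leq\varepsilon_1+\prod_{j\geq 2}\Big|\int f_j\cdot u_jf_j\Big|.$$
The last product is always $\leq 1$, and it is $\leq\varepsilon_2$ unless
$|u_j|\leq M'$ for all $j$. For a fixed $a$, this exception occurs for at most
$v(M')^{k-1}$ indices $b$, because the configurations $h_b\mathbf x$ are
distinct. Substituting into \eqref{cs}, we obtain \eqref{basic}.

\subsection{}

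To prove part (1), fix $\varepsilon>0$. Since the action is mixing and
$\int f_j=0$, we can choose $M'$ so that $\varepsilon_2<\varepsilon$. Next,
choose $M$ so that the last term of \eqref{basic} is $<\varepsilon$. Neither
choice depends on $\mathbf g$.

The set $\{u:|u|\leq L\}$ is compact, so it meets finitely many cosets $uU$.
Hence only finitely many functions enter the definition of $\varepsilon_1$.
By the induction hypothesis, $\varepsilon_1<\varepsilon$ once
$\Delta(\mathbf g)$ is large. For such $\mathbf g$ we have
$|E_k(\mathbf f;\mathbf g)|^2<3\varepsilon$. As the action on $\CB$ is proper,
this proves part (1).

\subsection{}

For part (2), let $A,\delta$ be constants for which \eqref{exp} holds in the
orders $2$ and $k-1$. Write $\Delta=\Delta(\mathbf g)$. If $|u|\leq L$, then
$$[K:K\cap uUu^{-1}]\leq |K\cdot uo|\cdot[K:U]\leq v(L)\,[K:U].$$
So the $k-1$ functions $f_j\cdot u_jf_j$ are invariant under a common open
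subgroup of $K$ of index at most $[K:U]^k\,v(L)^{k-1}$. Consequently,
$$\varepsilon_1\leq A\,[K:U]^{kA}\,v(L)^{(k-1)A}\,e^{-\delta\Delta},\qquad
\varepsilon_2\leq A\,[K:U]^A\,e^{-\delta M'}.$$

Take $M=\eta\Delta$ and $M'=\eta'M$, where
$$\eta=\min\Big(\frac12,\ \frac{\delta}{4ckA}\Big),\qquad
\eta'=\frac{\log 2}{2ckC}.$$
If $\Delta\geq 2C$, then $\Delta\geq M+C$, and \eqref{basic} applies. By
\eqref{growth}, up to a constant and a fixed power of $[K:U]$, its three
terms are bounded by
$$e^{-\delta\Delta/2},\qquad e^{-\delta\eta\eta'\Delta},\qquad
2^{-\eta\Delta/(2C)},$$
respectively. If $\Delta<2C$, we use the trivial bound
$|E_k(\mathbf f;\mathbf g)|\leq 1$. This gives \eqref{exp} in the order $k$,
with constants of the required kind.

\section{Proof of Main Lemma \ref{key}}

\subsection{}

Take a chain $N_0\subset\dots\subset N_m$ as in Sect. \ref{slow def} for
$R=\max_j d(o,x_j)$. The sets $Y_i$ are closed and convex, they contain $o$,
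and they decrease with $i$. Put
$$D_i=\max_j\, d(x_j,Y_i).$$
Conditions (i), (ii) and (iii) give
$$D_0=0,\qquad D_m\geq R-C\geq M,\qquad D_i\leq D_{i+1}\leq D_i+C.$$

Let $n$ be the first index with $D_n\geq M$, and set $N=N_n$. Then
$D_n\leq M+C$. Each $x_j$ is within distance $D_n$ of a point fixed by $N$,
which proves property (1).

\subsection{}

Let $t_i$ be the cardinality of the orbit $N_i\mathbf x$. It is finite, since
$N_i\subset K$. As $N_i$ is normal in $N_{i+1}$, the orbit $N_{i+1}\mathbf x$
is a disjoint union of $N_i$-orbits of equal size. Thus either $t_{i+1}=t_i$
or $t_{i+1}\geq 2t_i$.

Suppose that $t_{i+1}=t_i$. Then $N_{i+1}=N_i\cdot P$, where $P$ is the
stabilizer of $\mathbf x$ in $N_{i+1}$. The group $P$ normalizes $N_i$, and
hence preserves $Y_i$. Since $\CB$ is CAT(0), there is a unique point
$y_j\in Y_i$ nearest to $x_j$, and $P$ must fix it. Therefore
$y_j\in Y_{i+1}$ for all $j$, and $D_{i+1}=D_i$.

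So $t_i$ at least doubles each time that $D_i$ increases. The sequence $D_i$
climbs from $0$ to $D_n\geq M$ by steps of size $\leq C$, so it increases at
least $M/C$ times. Hence $t_n\geq 2^{M/C}$, which is property (2).

\section{Proof of Proposition \ref{euclid}}

\subsection{}

Fix an apartment $\BA$ containing the special vertex $o$, and regard it as a
Euclidean vector space with origin $o$. The finite Weyl group $W_0$ acts on
$\BA$ irreducibly and non-trivially. Let $\BA^+$ be a closed Weyl chamber.

We will use the vector distance $\sigma(x,y)\in\BA^+$ between points
$x,y\in\CB$. To compute it, one identifies an apartment containing $x$ and $y$
with $\BA$ by a type-preserving isomorphism, and takes the dominant
$W_0$-conjugate of $y-x$. The function $\sigma$ is $\Gamma$-invariant, and
\begin{equation} \label{lip}
|\sigma(x,y)-\sigma(x',y)|\leq d(x,x').
\end{equation}
Indeed, \eqref{lip} is clear inside one apartment. The general case follows
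by applying a retraction centered at a chamber containing $y$, since it
preserves $\sigma(\cdot,y)$ and does not increase distances.

There exists $\kappa>0$ such that, for every $\xi\in\BA$, the convex hull of
$W_0\xi$ contains the ball of radius $\kappa|\xi|$ around the origin. To see
this, note that for unit vectors $\xi,\zeta$ the scalar products
$(\zeta,w\xi)$, $w\in W_0$, have sum $0$ and do not all vanish. Hence their
maximum is positive, and by compactness it is bounded below by some
$\kappa>0$.

\subsection{}

Let $N$ be a normal subgroup of $\Gamma_o$, with fixed-point set $Y$, and put
$\Omega=Y\cap\BA$. By strong transitivity, every $y\in\CB$ is
$\Gamma_o$-conjugate to the point $\sigma(o,y)\in\BA^+$. Therefore $\Omega$ is
convex and $W_0$-invariant, and
\begin{equation} \label{radial}
Y=\{y\in\CB:\ \sigma(o,y)\in\Omega\}.
\end{equation}
In particular,
\begin{equation} \label{round}
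y\in Y\ \Longrightarrow\ B\big(o,\kappa\, d(o,y)\big)\subset Y.
\end{equation}

Since $\Gamma$ is transitive on chambers, there is $r>0$ such that the
symmetric set
$$\Sigma=\{g\in\Gamma:\ d(o,go)\leq r\}$$
generates $\Gamma$. We take $C=r/\kappa$. Let $N^+$ be the subgroup generated
by the conjugates $gNg^{-1}$, $g\in\Sigma$. It contains $N$, it is normalized
by $\Gamma_o$, and its fixed-point set is
$$Y^+=\bigcap_{g\in\Sigma}gY.$$

\begin{lem} \label{shrink}
Suppose that $Y\not\subset B(o,C)$. Then $N^+\subset\Gamma_o$, and every point
of $Y$ is at distance $\leq C$ from $Y^+$.
\end{lem}

\begin{proof}
By \eqref{round} we have $B(o,r)\subset Y$. Hence $g^{-1}o\in Y$ for all
$g\in\Sigma$, that is, $o\in Y^+$. This proves the first assertion, and also
the second one for the points of $B(o,C)$.

Now let $y\in Y$ satisfy $d(o,y)>C$, and let $y'$ be the point of the segment
$[o,y]$ at distance $C$ from $y$. Put $\xi=\sigma(o,y)$ and $\theta=C/|\xi|$,
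so that $\sigma(o,y')=(1-\theta)\xi$. The convex set $\Omega$ contains both
$\xi$ and the ball of radius $\kappa|\xi|$ around the origin. Therefore it
contains the ball of radius $\theta\kappa|\xi|=r$ around $\sigma(o,y')$.

By \eqref{lip}, for $g\in\Sigma$ the vector
$\sigma(o,g^{-1}y')=\sigma(go,y')$ lies in that ball. By \eqref{radial} we
obtain $g^{-1}y'\in Y$. Thus $y'\in Y^+$.
\end{proof}

\subsection{}

Given $R$, let $N_0$ be the pointwise stabilizer of $B(o,R)$ in $\Gamma$. It
is a normal subgroup of finite index in $\Gamma_o$.

The group $\Gamma_o$ is infinite. Indeed, the stabilizer of a chamber
containing $o$ is transitive on the chambers at a given Weyl distance $w$
from it, and by thickness there are at least $2^{\ell(w)}$ of those. Hence
$N_0\neq 1$ and $Y_0\neq\CB$. By \eqref{round}, the set $Y_0$ is bounded.

As long as $Y_i\not\subset B(o,C)$, define $N_{i+1}=N_i^+$. By
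Lemma \ref{shrink}, this produces an increasing sequence of normal subgroups
of $\Gamma_o$ satisfying (i) and (iii). We have
$$o\in Y_i=\bigcap_{g\in\Sigma^i}gY_0.$$
If the sequence were infinite, the bounded set $Y_0$ would contain the whole
orbit $\Gamma o$, which is impossible. So it stops at some index $m$, and then
(ii) holds. This proves Proposition \ref{euclid}.

\section{Proof of Proposition \ref{km}}

\subsection{}

The argument of the previous section depends on the flatness of apartments.
In the Kac--Moody case we will use instead a refinement of the usual
filtration of the Borel subgroup by the height of roots (cf. \cite{Rou}).
For the standard facts on Kac--Moody groups used below we refer to \cite{Ma}.

Let $(W,S)$ be the Weyl group. We may assume that it is infinite, since
otherwise $\CB$ is bounded and there is nothing to prove. Let $Q$ and $Q^\vee$
be the free abelian groups on the simple roots $\alpha_s$ and on the simple
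coroots $\alpha_s^\vee$. By a {\it root} we always mean a real root, and
$\Phi^+$ is the set of positive roots. A root $\alpha$ is positive if and
only if its coroot $\alpha^\vee$ is. For $w\in W$ put
$$\Inv(w)=\{\beta\in\Phi^+:\ w^{-1}\beta<0\}.$$
If $w\alpha_s<0$, then $\Inv(ws)=\Inv(w)\setminus\{-w\alpha_s\}$.

We will need the well-known rule that, for any two roots,
\begin{equation} \label{sign}
\pair{\alpha}{\beta^\vee}>0\iff\pair{\beta}{\alpha^\vee}>0.
\end{equation}
To check it, we may conjugate so that $\beta=\alpha_s$, and assume that
$\alpha\neq\pm\alpha_s$. If $\alpha>0$, the two conditions say that
$s_\alpha\alpha_s^\vee<0$ and that $s_\alpha\alpha_s<0$, and these are
equivalent. If $\alpha<0$, we apply this to the positive root $-s\alpha$,
for which the two pairings are the same as for $\alpha$.

\subsection{}

Call $\gamma\in\Phi^+$ {\it extreme} if there is a homomorphism
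$\phi:Q\to\BR$ such that $\phi(\gamma)>0$ and $\phi(\gamma)>\phi(\alpha)$ for
every other $\alpha\in\Phi^+$. The following lemma is a relative of the
theorem of Brink and Howlett \cite{BH} on the finiteness of the set of
elementary roots.

\begin{lem} \label{extreme}
There are only finitely many extreme roots.
\end{lem}

\begin{proof}
Let $\gamma$ be extreme. Suppose that $\gamma\neq\alpha_s$ and that
$b=\pair{\alpha_s}{\gamma^\vee}$ is positive. The root
$-s_\gamma\alpha_s=b\gamma-\alpha_s$ has a positive coefficient, so it is
positive. It is different from $\gamma$, and hence
$$b\,\phi(\gamma)=\phi(\alpha_s)+\phi(b\gamma-\alpha_s)<2\phi(\gamma).$$
It follows that $\pair{\alpha_s}{\gamma^\vee}\leq 2$ for every extreme
$\gamma$ and every $s\in S$.

Assume that there is an infinite sequence $\gamma_1,\gamma_2,\dots$ of
distinct extreme roots. After passing to a subsequence, we may assume that
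they have the same support $J\subset S$, that each coefficient of
$\gamma_i^\vee$ is non-decreasing in $i$, and that each of the integers
$\pair{\alpha_s}{\gamma_i^\vee}$ is non-increasing in $i$.

For $j>1$ we then have
$\pair{\gamma_j}{\gamma_1^\vee}\geq\pair{\gamma_j}{\gamma_j^\vee}=2$. By
\eqref{sign}, $\pair{\gamma_1}{\gamma_j^\vee}>0$ for all $j$. Therefore, for
$s\in J$, the sequence $\pair{\alpha_s}{\gamma_j^\vee}$ is bounded below, and
so it is eventually constant. Thus, for large $i<j$,
$$\pair{\gamma_i}{\gamma_j^\vee}=\pair{\gamma_i}{\gamma_i^\vee}=2,\qquad
\pair{\gamma_j}{\gamma_i^\vee}=\pair{\gamma_j}{\gamma_j^\vee}=2.$$
The root $-s_{\gamma_j}\gamma_i=2\gamma_j-\gamma_i$ has the coroot
$2\gamma_j^\vee-\gamma_i^\vee$, which is positive. So $\gamma_j$ is the
midpoint of the two other positive roots $\gamma_i$ and $2\gamma_j-\gamma_i$.
This contradicts the assumption that $\gamma_j$ is extreme.
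\end{proof}

\subsection{}

Fix a homomorphism $\sh:Q\to\BR$ whose values on the simple roots are positive
and linearly independent over $\BQ$. We can enumerate
$\Phi^+=\{\beta_1,\beta_2,\dots\}$ so that $\sh(\beta_1)<\sh(\beta_2)<\dots$.
Put
$$\Omega_n=\{w\in W:\ \Inv(w)\subset\{\beta_1,\dots,\beta_n\}\}.$$
These sets increase and exhaust $W$, and $\Omega_0=\{1\}$. Let $C_0$ be the
largest height, in the ordinary sense, of an extreme root.

\begin{lem} \label{step}
For $n\geq 1$ and $w\in\Omega_n$ there exists $w'\in\Omega_{n-1}$ with
$\ell(w^{-1}w')\leq C_0$.
\end{lem}

\begin{proof}
We may assume that $\beta_n\in\Inv(w)$. Put $\gamma=-w^{-1}\beta_n\in\Phi^+$
and $\phi=-\sh\circ w$. For $\alpha\in\Phi^+$ we have $\phi(\alpha)>0$ exactly
when $-w\alpha\in\Inv(w)$. In that case
$\phi(\alpha)\leq\sh(\beta_n)=\phi(\gamma)$, with equality only for
$\alpha=\gamma$. Thus $\gamma$ is extreme. We will show, by induction on the
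height of $\gamma$, that $w'$ can be found with $\ell(w^{-1}w')$ at most this
height.

If $\gamma=\alpha_s$, take $w'=ws$. Otherwise choose $s$ with
$\pair{\gamma}{\alpha_s^\vee}>0$; it exists because
$\pair{\gamma}{\gamma^\vee}=2$. Then $s\gamma$ is a positive root of smaller
height. The inequality $\phi(s\gamma)<\phi(\gamma)$ gives $\phi(\alpha_s)>0$,
that is, $w\alpha_s<0$. Hence $\Inv(ws)$ is obtained from $\Inv(w)$ by
removing one root, which is not $\beta_n$. So $ws\in\Omega_n$, and
$-(ws)^{-1}\beta_n=s\gamma$. The induction hypothesis applies to $ws$.
\end{proof}

\subsection{}

From now on $\Gamma$ will denote the minimal Kac--Moody group itself, over a
finite field $\BF$ of characteristic $p$. This does not affect slowness. Let
$U_\alpha=\{x_\alpha(t):t\in\BF\}$ be the root subgroups, and let
$\sB=\Gamma_o$ be the positive Borel subgroup. The chambers of $\CB$ are the
cosets $bw\sB$ with $b\in\sB$, $w\in W$. Each of them can be written as
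\begin{equation} \label{cell}
\Big(\prod_{\beta\in\Inv(w)}x_\beta(t_\beta)\Big)w\sB,
\end{equation}
where the product is taken in the order defined by a reduced expression
of $w$.

Let $U^{(n)}$ be the smallest normal subgroup of $\sB$ that contains
$U_{\beta_i}$ for all $i>n$.

\begin{lem} \label{fixed}
The fixed-point set of $U^{(n)}$ in $\CB$ is the union $Z_n$ of the closed
chambers $bw\sB$ with $b\in\sB$ and $w\in\Omega_n$.
\end{lem}

\begin{proof}
Both sets are $\sB$-invariant, so it is enough to compare them inside the
standard apartment.

Let $y$ be a point of this apartment fixed by $U^{(n)}$. The chambers of the
apartment that contain $y$ form a coset $wW_J$, in which we take $w$ of
minimal length. The stabilizer of $y$ is $wP_Jw^{-1}$, where
$P_J=\sB W_J\sB$. For $\beta\in\Inv(w)$ the root $w^{-1}\beta$ is negative,
and by the minimality of $w$ it is not a root of $W_J$. Hence
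$U_\beta\not\subset wP_Jw^{-1}$. This forces $w\in\Omega_n$, so $y\in Z_n$.

Conversely, let $w\in\Omega_n$ and $u\in U^{(n)}$. Write $uw\sB=u'w\sB$ with
$u'=\prod x_\beta(t_\beta)$ as in \eqref{cell}. We must show that all
$t_\beta$ vanish. Suppose not, and let $\beta$ be the root with
$t_\beta\neq 0$ for which $\sh(\beta)$ is smallest. Note that
$\sh(\beta)\leq\sh(\beta_n)$.

The coroot $w^{-1}\beta^\vee$ is $W$-conjugate to a simple coroot, so it is a
primitive vector of $Q^\vee$. Hence there is a fundamental weight $\lambda$
such that $\pair{w\lambda}{\beta^\vee}$ is prime to $p$. Let $V$ be the
$\BF$-vector space obtained from the standard integral form of the
irreducible module of highest weight $\lambda$. It is graded by $\lambda+Q$.
The group $\Gamma$ acts on it, with $x_\alpha(t)$ acting as
$\sum_m t^me_\alpha^{(m)}$, where the $e_\alpha^{(m)}$ are the divided powers
of the root vector $e_\alpha$. Let $\xi\in V$ be a non-zero vector of the
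extremal weight $w\lambda$. Its line is preserved by $w\sB w^{-1}$, and
therefore $u'\xi$ is a multiple of $u\xi$.

We now compare the components of these two vectors in the weight
$w\lambda+\beta$. Since $w^{-1}\beta<0$, we have $e_{-\beta}\xi=0$, and so
$$e_{-\beta}e_\beta\,\xi=\pm\pair{w\lambda}{\beta^\vee}\,\xi\neq 0.$$
By the choice of $\beta$, the component of $u'\xi$ equals
$t_\beta e_\beta\xi$, which is thus non-zero.

On the other hand, consider the set of $b\in\sB$ such that $b-1$ maps every
weight space $V_\nu$ into the sum of the $V_{\nu+\tau}$ with
$\sh(\tau)>\sh(\beta_n)$. Since the elements of $\sB$ never lower weights,
this set is a normal subgroup of $\sB$. It contains $U_{\beta_i}$ for $i>n$,
and hence it contains $u$. So the component of $u\xi$ in the weight
$w\lambda+\beta$ is zero, a contradiction.
\end{proof}

\subsection{}

Let $d_0$ be the diameter of a chamber of $\CB$, and put $C=(C_0+1)d_0$. Given
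$R$, choose $m$ so large that $B(o,R)\subset Z_m$. This is possible because a
ball meets finitely many chambers. Set $N_i=U^{(m-i)}$ for $0\leq i\leq m$.

This is an increasing chain of normal subgroups of $\Gamma_o$, and
$Y_i=Z_{m-i}$ by Lemma \ref{fixed}. Condition (i) holds by the choice of $m$.
Condition (ii) holds because $Z_0$ is the fundamental chamber. Finally, by
Lemma \ref{step}, each chamber $bw\sB$ of $Z_n$ is joined by a gallery of
length $\leq C_0$ to a chamber $bw'\sB$ of $Z_{n-1}$, which gives (iii).

Proposition \ref{km} follows, and with it Theorems \ref{main} and \ref{rate}.

\begin{thebibliography}{BM2}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, {\em Buildings: theory and
applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[BEG]{BEG} M.~Bj\"orklund, M.~Einsiedler and A.~Gorodnik,
{\em Quantitative multiple mixing}, J. Eur. Math. Soc. 22 (2020),
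arXiv:1701.00945.

\bibitem[BH]{BH} B.~Brink and R.~Howlett, {\em A finiteness property and an
automatic structure for Coxeter groups}, Math. Ann. 296 (1993).

\bibitem[BM1]{BM1} M.~Burger and S.~Mozes, {\em Groups acting on trees: from
local to global structure}, Publ. Math. IH\'ES 92 (2000).

\bibitem[BM2]{BM2} M.~Burger and S.~Mozes, {\em Lattices in product of trees},
Publ. Math. IH\'ES 92 (2000).

\bibitem[CT]{CT} P.-E.~Caprace and A.~Thom, {\em On the Howe--Moore property
for automorphism groups of buildings}, arXiv:2606.27993.

\bibitem[GTT]{GTT} A.~Gorodnik, R.~Takloo-Bighash and Yu.~Tschinkel,
{\em Multiple mixing for adele groups and rational points}, arXiv:1112.5743.

\bibitem[HM]{HM} R.~Howe and C.~C.~Moore, {\em Asymptotic properties of
unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[Ko]{Ko} I.~Konstantoulas, {\em Effective multiple mixing in
semidirect product actions}, arXiv:1310.6974.

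\bibitem[Le]{Le} F.~Ledrappier, {\em Un champ markovien peut \^etre d'entropie
nulle et m\'elangeant}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem[Ma]{Ma} T.~Marquis, {\em An introduction to Kac--Moody groups over
fields}, EMS Textbooks in Mathematics, 2018.

\bibitem[Mo]{Mo} S.~Mozes, {\em Mixing of all orders of Lie groups actions},
Invent. Math. 107 (1992); erratum, ibid. 119 (1995).

\bibitem[Oh]{Oh} H.~Oh, {\em Uniform pointwise bounds for matrix coefficients
of unitary representations and applications to Kazhdan constants}, Duke Math.
J. 113 (2002).

\bibitem[Ro]{Ro} V.~A.~Rokhlin, {\em On endomorphisms of compact commutative
groups}, Izv. Akad. Nauk SSSR Ser. Mat. 13 (1949).

\bibitem[Rou]{Rou} G.~Rousseau, {\em Groupes de Kac--Moody d\'eploy\'es sur un
corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France 144 (2016).

\end{thebibliography}
\end{document}
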